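\documentclass{article}
\usepackage[text={6.2in, 7.9in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate,cite,titlesec,indentfirst,hyperref}
\titlelabel{\thetitle.\,\,}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand\dP{\mathds{P}}
\newcommand\dR{\mathds{R}}
\newcommand\dE{\mathds{E}}
\newcommand\dZ{\mathds{Z}}
\newcommand\bi{\mathds{1}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\fF{\mathfrak{F}}
\newcommand\ep{\varepsilon}
\newcommand\om{\overline m}

\begin{document}

\title{Pathwise uniqueness and the boundary of the support for sublinear stochastic heat equations with colored noise}
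\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonnegative solutions of
$$\partial_t u=\Delta u+u^\lambda\dot F(t,x),\qquad (t,x)\in(0,\infty)\times\dR^d,$$
where $\lambda\in(0,1)$ and the Gaussian noise $\dot F$ is white in time with spatial correlation $f$. Pathwise uniqueness was known for $\lambda\geq1/2$ if $f$ is bounded, and for $\lambda>1/2+\alpha/4$ if $f(x)=|x|^{-\alpha}$. We prove that for \emph{every} $\lambda\in(0,1)$ and every $d\geq1$ the equation has a pathwise unique strong nonnegative solution, provided that $f$ is continuous, or that $f(x)=|x|^{-\alpha}$ with $\alpha$ small in terms of $\lambda$ and $d$. Thus the Yamada--Watanabe exponent $1/2$ is not a barrier for nonnegative solutions, even for some distribution-valued noises. Uniqueness follows from an estimate for the boundary of the support. This estimate also shows that the boundary at a fixed time has Hausdorff dimension $d-1$ when $f$ is continuous, and dimension close to $d-1$ when $\alpha$ is small.
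\end{abstract}

\section{Introduction}

This paper is about uniqueness, and about the shape of the support, for nonnegative solutions of
\begin{equation}\label{eq:main}
\partial_t u(t,x)=\Delta u(t,x)+u(t,x)^\lambda\dot F(t,x),\quad (t,x)\in(0,\infty)\times\dR^d;\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $\lambda\in(0,1)$, the function $u_0$ is bounded, continuous and nonnegative, and $\dot F$ is a centered Gaussian noise with
$$\dE[\dot F(t,x)\dot F(s,y)]=\delta_0(t-s)f(x-y).$$
The \emph{correlation function} $f$ is nonnegative and nonnegative definite.

Because $\lambda<1$, the noise overwhelms diffusion where $u$ is small, and compactly supported data produce compactly supported solutions. For space-time white noise on the line this is due to Mueller and Perkins \cite{MP92}, Shiga \cite{Shiga} and Krylov \cite{Krylov}. Han, Kim and Yi \cite{HKY} proved it in all dimensions for every colored noise satisfying the reinforced Dalang condition; see \cite{HKY24,HKY26} for later work on the line. The theorem of \cite{HKY} is a statement about all weak solutions, and it leaves two basic questions open. Is there only one solution? What does the free boundary $\partial\{u>0\}$ look like?

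The known uniqueness theorems for \eqref{eq:main} rely on the H\"older continuity of the coefficient. For ordinary stochastic equations, exponent $1/2$ suffices by Yamada and Watanabe \cite{YW}, and Girsanov's example \cite{Girsanov} shows that smaller exponents do not. Mytnik, Perkins and Sturm \cite{MPS} proved pathwise uniqueness for $\lambda\geq1/2$ when $f$ is bounded, and for $\lambda>(1+\alpha)/2$ when $f$ is a Riesz kernel $|x|^{-\alpha}$. Rippl and Sturm \cite{RS} improved the latter condition to
\begin{equation}\label{eq:RS}
\lambda>\tfrac12+\tfrac\alpha4 .
\end{equation}
White noise on the line corresponds to $\alpha=1$. There, pathwise uniqueness holds for $\lambda>3/4$ by Mytnik and Perkins \cite{MP11} and for $\lambda=3/4$ by Li, Xiong and Yang \cite{LXY}. It fails for signed solutions when $\lambda<3/4$ \cite{MMP14}.

It has long been asked whether nonnegativity allows smaller exponents. For white noise, the answers so far are negative. Pathwise uniqueness fails in the presence of immigration for $\lambda\leq1/2$ \cite{BMP,Chen}, and Li and Sun \cite{LS} recently showed that it fails for $\lambda=1/2$ without immigration. Uniqueness in law for white noise has been obtained by duality \cite{Mytnik}, or for nondegenerate coefficients \cite{YHan}, but neither approach applies to \eqref{eq:main} with colored noise. We know of no uniqueness theorem for \eqref{eq:main} with colored noise and $\lambda<1/2$, pathwise or in law.

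Our main result (Theorem \ref{thm:unique}) is that \eqref{eq:main} is well posed in the class of nonnegative solutions for every $\lambda\in(0,1)$ and $d\geq1$. This holds for all continuous correlation functions, and for Riesz kernels with $0<\alpha\leq\alpha_0(\lambda,d)$, for which the noise is not a function of $x$. Our second result (Theorem \ref{thm:boundary}) is that the free boundary at a fixed time has dimension $d-1$ for continuous $f$, and dimension close to $d-1$ for small $\alpha$. In contrast, for white noise on the line and $\lambda=1/2$, the boundary is a fractal of dimension strictly between $0$ and $1$ \cite{MMP17,HP}.

The two results are proved together. Set
\begin{equation}\label{eq:beta}
\beta:=\frac{2-\alpha}{2(1-\lambda)},
\end{equation}
with $\alpha=0$ for continuous $f$. By scaling, $u$ should be of size $r^\beta$ at distance $r$ from its zero set. Replace $u^\lambda$ by a linear function below the level $r^\beta$. During a time $r^2$ this creates an error of size $r^\beta$, but only near the layer $\{0<u<r^\beta\}$. Since Lipschitz equations are contractive in $L_1$, these errors are not amplified later. If a given point lies near the layer with probability $r^\chi$, the total error is therefore $r^{\beta+\chi-2}$. The trivial exponent $\chi=0$ gives exactly \eqref{eq:RS}. We prove that $\chi$ can be taken close to $1$. This is enough for every $\lambda>0$, because $\beta>1$ as soon as $\alpha<2\lambda$.

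The bound on the layer has two parts. When $f$ is constant, the function $w=u^{1-\lambda}/(1-\lambda)$ formally solves an equation with \emph{additive} noise. We regularize this equation so that $w$ continues to negative values outside the support. Two applications of the maximum principle then show that $w$ is Lipschitz in $x$ and that $w(t,x)$ has a bounded density. This gives $\chi=1$. A general $f$ cannot be treated by this transformation, since $w$ need not satisfy It\^o's formula. But at small scales $f$ is close to a constant. We construct a functional of the rescaled solution whose expectation decreases by a fixed factor from one scale to the next (Lemma \ref{lem:key}). Compactness transfers this property from constant $f$ to all nearby $f$.

Several ideas come from elsewhere. Summing short-time errors against an $L_1$ stability bound is the scheme of \cite{LXY}, where the comparison process is linear and the errors are controlled by H\"older continuity alone. The relevance of low densities to uniqueness appears in \cite{LS}, where their abundance produces nonuniqueness. The substitution $w=u^{1-\lambda}/(1-\lambda)$ is Lamperti's transform, and power substitutions of this kind are standard for the Alt--Phillips problem \cite{AP}. The gradient bound uses Bernstein's method. Transferring a one-scale estimate by compactness is familiar from elliptic regularity \cite{Caffarelli}. Lemma \ref{lem:extinct} is a local form of the argument of \cite{Krylov,HKY}.

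Section \ref{sec:main} contains the assumptions and the theorems. In Section \ref{sec:proof} we deduce the theorems from three lemmas. The main one is proved in Sections \ref{sec:key} and \ref{sec:const}, and the other two in Section \ref{sec:extinct} and Appendix \ref{sec:moments}.

We use the following notation. The open ball with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. We write $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, $P_tv=p_t*v$ and $(v,\phi)=\int v\phi\,dx$. The norm of $L_p(\Omega)$ is $\|\cdot\|_p$. The norm $\|\cdot\|_{C^\gamma}$ is the sum of the supremum norm and the H\"older seminorm for the Euclidean distance. The letter $N$ stands for positive constants that may change from line to line.

\section{Main Results}\label{sec:main}

We work on a probability space with a filtration $\{\cF_t\}$ satisfying the usual conditions. The noise $F$ is a martingale measure in the sense of \cite{Walsh,Dalang}. It is adapted, and its increments after time $t$ are independent of $\cF_t$.

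\begin{assumption}\label{ass:f}
The correlation function has the form $f(x)=|x|^{-\alpha}g(x)$. Here $\alpha\in[0,2\wedge d)$, and $g$ is continuous with $g(0)>0$ and $0\leq g\leq g(0)$.
\end{assumption}

\begin{remark}
The case $\alpha=0$ consists of all nonzero continuous correlation functions, with no condition on the modulus of continuity or on the decay. Examples are $f\equiv1$, $f(x)=\exp(-|x|^\vartheta)$ with $\vartheta\in(0,2]$, and compactly supported continuous $f$. The case $\alpha>0$ contains the Riesz kernels and their products with continuous correlation functions.
\end{remark}

\begin{assumption}\label{ass:u0}
The function $u_0$ is nonrandom, bounded, continuous and nonnegative.
\end{assumption}

\begin{definition}\label{def:sol}
A solution of \eqref{eq:main} is an adapted, continuous and nonnegative random field $u$ with the following properties.
\begin{enumerate}[(i)]
\item There is a constant $A$ such that $\sup_{t\leq T,\,x\in\dR^d}e^{-A|x|}u(t,x)<\infty$ almost surely for every $T$.
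\item For every $\phi\in C_c^\infty(\dR^d)$, almost surely for all $t\geq0$,
$$(u(t,\cdot),\phi)=(u_0,\phi)+\int_0^t(u(s,\cdot),\Delta\phi)\,ds+\int_0^t\!\!\int_{\dR^d}u(s,x)^\lambda\phi(x)\,F(ds,dx).$$
\end{enumerate}
\end{definition}

Condition (i) is satisfied by the $C_{tem}$-valued solutions of \cite{HKY,MPS}. Assumptions \ref{ass:f} and \ref{ass:u0} are in force in both theorems. For $a\in(0,1]$ define the Lipschitz function
$$h_a(z):=\min\{z_+^\lambda,\ a^{\lambda-1}z_+\},$$
and let $u^a$ be the unique solution of \eqref{eq:main} with $h_a(u)$ in place of $u^\lambda$.

\begin{theorem}[\bf Strong existence and pathwise uniqueness]\label{thm:unique}
Let $d\geq1$, let $I\subset(0,1)$ be a compact interval, and let $0<\ep<\min I$. There is $\alpha_0=\alpha_0(d,I,\ep)>0$ such that the following hold whenever $\lambda\in I$ and $0\leq\alpha\leq\alpha_0$.
\begin{enumerate}[(i)]
\item Equation \eqref{eq:main} has a solution adapted to the completed filtration of $F$. Any two solutions with the same noise and the same initial data are indistinguishable. In particular, uniqueness in law holds.
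\item If $u$ and $u'$ are driven by the same noise and start from $u_0$ and $u_0'$, then
$$\dE|u(t,x)-u'(t,x)|\leq P_t|u_0-u_0'|(x).$$
If $u_0\leq u_0'$, then $u\leq u'$ almost surely.
\item For every $T>0$ there is $N$ such that, for all $a\in(0,1]$,
$$\sup_{t\leq T}\sup_{x\in\dR^d}\dE|u(t,x)-u^a(t,x)|\leq Na^{\lambda-\ep}.$$
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Nonnegativity is essential. If $f$ is constant, the solutions of Girsanov's equation $dX=|X|^\lambda dW$ are spatially constant signed solutions, and they are not unique for $\lambda<1/2$.
\item In view of \cite{LS}, some restriction on the roughness of the noise is to be expected. Our $\alpha_0$ comes from a compactness argument and is not explicit. We do not determine the largest admissible $\alpha$.
\end{enumerate}
\end{remark}

Write $\Gamma_t:=\partial\{x:u(t,x)>0\}$ for the free boundary at time $t$, and recall $\beta$ from \eqref{eq:beta}.

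\begin{theorem}[\bf Boundary of the support]\label{thm:boundary}
Let $d,I,\ep$ be as above. There is $\alpha_0=\alpha_0(d,I,\ep)>0$ such that the following hold for $\lambda\in I$, $0\leq\alpha\leq\alpha_0$ and every fixed $t>0$.
\begin{enumerate}[(i)]
\item There is $N$ such that, for all $x\in\dR^d$ and $r\in(0,1)$,
$$\dP\Big(\sup_{B_r(x)}u(t,\cdot)>0\ \text{ and }\ \inf_{B_r(x)}u(t,\cdot)<r^\beta\Big)\leq Nr^{1-\ep}.$$
\item Almost surely, $\dim_H\Gamma_t\leq d-1+\ep$.
\item If $u_0$ has compact support, then almost surely on $\{u(t,\cdot)\not\equiv0\}$ the set $\Gamma_t$ has positive $(d-1)$-dimensional Hausdorff measure. If moreover $f$ is continuous, then $\dim_H\Gamma_t=d-1$ almost surely on this event.
\end{enumerate}
\end{theorem}

\section{Proof of Theorems \ref{thm:unique} and \ref{thm:boundary}}\label{sec:proof}

From now on $\lambda\in I$ and $\alpha\leq1/4$, so that
$$7/8\leq\beta\leq\beta_*:=(1-\max I)^{-1}.$$
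Multiplying $u$ by a constant multiplies $f$ by a constant, so we normalize $g(0)=2$. For $\eta\in(0,1/4]$, let $\fF(\eta)$ be the class of correlation functions $|x|^{-\alpha}g(x)$ as in Assumption \ref{ass:f} with
$$g(0)=2,\qquad\alpha\leq\eta,\qquad g\geq2-\eta\ \text{ on }B_{1/\eta}.$$

The lemmas below involve only the law of the solution. By an \emph{$f$-solution from $v$} we mean a continuous nonnegative field $u$ with nonrandom initial value $v$, satisfying Definition \ref{def:sol}(i), such that
$$M_t(\phi):=(u(t,\cdot),\phi)-(v,\phi)-\int_0^t(u(s,\cdot),\Delta\phi)\,ds$$
is a continuous local martingale for each $\phi\in C_c^\infty$, with
\begin{equation}\label{eq:qv}
\langle M(\phi)\rangle_t=\int_0^t\!\!\iint\phi(x)\phi(y)u(s,x)^\lambda u(s,y)^\lambda f(x-y)\,dx\,dy\,ds .
\end{equation}
For $r\in(0,1]$, $t\geq0$ and $x\in\dR^d$, put
$$u_{r,t,x}(s,y):=r^{-\beta}u(t+r^2s,x+ry),\qquad v_{r,t,x}:=u_{r,t,x}(0,\cdot),\qquad f_r(y):=|y|^{-\alpha}g(ry).$$
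Martingale problems are stable under conditioning \cite[Chapter 6]{SV}. Together with a change of variables in \eqref{eq:qv}, this gives the following fact, which we use without further comment:
\begin{center}
\emph{conditionally on $u(t,\cdot)$, the field $u_{r,t,x}$ is almost surely an $f_r$-solution from $v_{r,t,x}$.}
\end{center}
If $\alpha\leq\eta$, then $f_r\in\fF(\eta)$ for all $r\leq r_0$, where $r_0=r_0(g,\eta)\in(0,1/2]$.

We measure a nonnegative function $v$ by the two quantities
$$m(v):=P_1v(0),\qquad \om(v):=\int_{\dR^d}v(y)e^{-|y|}\,dy .$$
Since $p_t(x-y)\leq N(\tau)e^{|x|-|y|}$ for $t\in[\tau,4]$,
\begin{equation}\label{eq:mbar}
m(v)\leq N\om(v),\qquad P_tv(x)\leq N(\tau)\,\om(v)e^{|x|}\quad(0<\tau\leq t\leq4).
\end{equation}
In the next three lemmas, constants depend only on $d$, $I$ and the parameters shown.

\begin{lemma}\label{lem:moments}
Let $0\leq f(x)\leq2|x|^{-\alpha}$, let $u$ be an $f$-solution from $v$, and let $p\geq2$.
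\begin{enumerate}[(i)]
\item For $0\leq s\leq t\leq4$, we have $\dE u(t,x)=P_tv(x)$ and
$$\big\|P_{t-s}u(s,\cdot)(x)-P_tv(x)\big\|_p\leq N(p)\,(1+P_tv(x))^\lambda .$$
\item For $\tau\in(0,1]$,
$$\Big\|\,\|u\|_{C^{1/4}([\tau,4]\times B_2(x))}\Big\|_p\leq N(p,\tau)(1+\om(v))e^{|x|}.$$
Consequently, $\big\|\sup_{[\tau,4]\times\dR^d}e^{-2|x|}u\big\|_p\leq N(p,\tau)(1+\om(v))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:extinct}
There are $c\in(0,1)$ and $N$ such that, for $f\in\fF(1/4)$ and every $f$-solution from $v$,
$$\dP\big(u\not\equiv0\text{ on }[1/2,4]\times B_1\big)\leq N\om(v)^c .$$
\end{lemma}

Thus $u$ is likely to vanish near the origin if $\om(v)$ is small, and is likely to be large there if $m(v)$ is large. For $\theta>0$, the functional
$$\Theta(v):=\frac{\om(v)^\theta}{(1+m(v))^2}$$
detects the states in between. The next lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
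For every $\ep\in(0,1)$ there are $\theta\in(0,c/2]$ with $\theta\beta_*\leq\ep$, and $q,\eta\in(0,1/4]$, with the following property. If $f\in\fF(\eta)$ and $u$ is an $f$-solution from $v$ with $\om(v)<\infty$, then
$$\dE\,\Theta(v_{q,1-q^2,0})\leq q^{1-\ep}\,\Theta(v).$$
\end{lemma}

We record two consequences of the first two lemmas. Let $f\in\fF(1/4)$ and $(s,y)\in[2,4]\times B_1$. Then $P_sv(y)\geq m(v)/N$, so Lemma \ref{lem:moments}(i) and Chebyshev's inequality give
\begin{equation}\label{eq:lowtail}
\dP(u(s,y)\leq2)\leq N(p)(1+m(v))^{-p}\qquad\text{for every }p>0 .
\end{equation}
If $m(v)\leq1$ we use Lemma \ref{lem:extinct} and $2\theta\leq c$. If $m(v)>1$ we use \eqref{eq:lowtail} with $p=4$, together with $\om(v)\geq1/N$. In both cases,
\begin{equation}\label{eq:transition}
\dP(0<u(s,y)<1)\leq N\Theta(v)^2 .
\end{equation}

It suffices to prove both theorems with $3\ep$ in place of $\ep$, where $3\ep<\min I$. Take $\theta,q,\eta$ from Lemma \ref{lem:key}, and put $\alpha_0:=\eta\wedge\ep$. For the rest of this section, $\alpha\leq\alpha_0$ and $u$ is \emph{any} solution of \eqref{eq:main}. Constants may now depend also on $\ep$, $g$, $\sup u_0$ and the time horizon. By Lemma \ref{lem:moments}(i), applied on successive time intervals, $\dE u(t,x)=P_tu_0(x)$, and all moments of $u(t,x)$ are bounded on $[0,T]\times\dR^d$.

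We claim that for $r\leq r_0$, $t\geq0$ and $x\in\dR^d$,
\begin{equation}\label{eq:decay}
\dE\,\Theta(v_{r,t,x})\leq Nr^{1-\ep}\big(1+(t+r^2)^{-1/2}\big).
\end{equation}
Put $t'=t+r^2$ and $\rho_j=rq^{-j}$. Let $n\geq0$ be the largest integer with $\rho_n\leq r_0\wedge\sqrt{t'}$, and write $\Theta_j=\Theta(v_{\rho_j,t'-\rho_j^2,x})$. Lemma \ref{lem:key}, applied to $u_{\rho_j,t'-\rho_j^2,x}$, gives $\dE\Theta_{j-1}\leq q^{1-\ep}\dE\Theta_j$ for $1\leq j\leq n$. Since $\dE u$ is bounded, Jensen's inequality gives $\dE\Theta_n\leq N\rho_n^{-\beta\theta}\leq N\rho_n^{-\ep}$. Hence $\dE\Theta_0\leq Nr^{1-\ep}/\rho_n$. As $\rho_n>q(r_0\wedge\sqrt{t'})$, this proves \eqref{eq:decay}.

\begin{proof}[\bf Proof of Theorem \ref{thm:unique}]
We use the following facts from \cite{CH}. Suppose that the coefficient is Lipschitz and vanishes at $0$, and that the initial function is nonnegative with at most exponential growth. Then the equation has a unique mild solution. It is nonnegative, its mean solves the heat equation, and ordered initial data give ordered solutions.

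Let $U,U'$ solve the equation with coefficient $h_a$ from time $s$ on, with $\cF_s$-measurable data $v,v'$. Both lie between the solutions started from $v\wedge v'$ and $v\vee v'$. Therefore
\begin{equation}\label{eq:contraction}
\dE|U(t,x)-U'(t,x)|\leq P_{t-s}\dE|v-v'|(x).
\end{equation}

\textbf{(Step 1)} We first prove (iii) for the given solution $u$. We may assume that $r:=a^{1/\beta}\leq r_0$. Put $t_j=jr^2$. Let $U^j$ solve the equation with coefficient $h_a$ from time $t_j$ on, starting from $u(t_j,\cdot)$. Set
$$\delta_j:=\sup_{t_j\leq t\leq t_{j+1}}\sup_x\dE|u(t,x)-U^j(t,x)| .$$
We have $U^0=u^a$, and for $t\in[t_n,t_{n+1}]$,
$$u-u^a=(u-U^n)+\sum_{j<n}(U^{j+1}-U^j).$$
Since $U^{j+1}=u$ at time $t_{j+1}$, \eqref{eq:contraction} yields
\begin{equation}\label{eq:telescope}
\sup_{t\leq T}\sup_x\dE|u(t,x)-u^a(t,x)|\leq\sum_{j\leq T/r^2}\delta_j .
\end{equation}

\textbf{(Step 2)} Fix $j$ and $x$. Let $\tilde u=u_{r,t_j,x}$, let $\tilde U$ be the same rescaling of $U^j$, and put $D=\tilde u-\tilde U$. The rescaling turns $h_a$ into $h_1$. So $D$ is the stochastic convolution of $\tilde u^\lambda-h_1(\tilde U)$ against a noise with correlation $f_r$, and
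$$|\tilde u^\lambda-h_1(\tilde U)|\leq|D|+\bi_{\{0<\tilde u<1\}} .$$
For a $\sigma$-field $\cG\subset\cF_{t_j}$, put $V=\dE[D^2\mid\cG]$ and $\pi=\dP(0<\tilde u<1\mid\cG)$. For $\tau\leq1$ we have $\sup(p_\tau*f_r)\leq N\tau^{-1/8}$. Hence, for any function $X$,
$$\iint p_\tau(y-z)p_\tau(y-z')f_r(z-z')|X(z)X(z')|\,dz\,dz'\leq N\tau^{-1/8}P_\tau(X^2)(y).$$
The It\^o isometry now gives $V\leq N\cK(V+\pi)$ on $[0,1]\times\dR^d$, where
$$\cK X(s,\cdot):=\int_0^s(s-s')^{-1/8}P_{s-s'}X(s',\cdot)\,ds' .$$
We iterate this inequality. By the semigroup property, $\sum_{k\geq1}(N\cK)^k\pi\leq N'\cK\pi$. Also $\dE(N\cK)^kV\to0$, because $\dE V$ is bounded. Thus
\begin{equation}\label{eq:V}
V\leq N\cK\pi .
\end{equation}
Since $\pi\leq1$, this already gives $\delta_j\leq Na$ for every $j$.

For $j\geq2$, take $\cG=\sigma(u(t_{j-2},\cdot))$. The balls $B_1(z)$ with $z\in d^{-1/2}\dZ^d$ cover $\dR^d$. By \eqref{eq:transition},
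$$\pi(s,y)\leq N\Theta(v_{r,t_{j-2},x+rz})^2\qquad\text{for }s\in[0,1],\ y\in B_1(z).$$
Moreover $\int_{B_1(z)}p_s\leq Ne^{-2|z|}$ for $s\leq1$. So \eqref{eq:V} implies
$$\dE\big[|D(s,0)|\,\big|\,\cG\big]\leq V(s,0)^{1/2}\leq N\sum_ze^{-|z|}\,\Theta(v_{r,t_{j-2},x+rz}).$$
Taking expectations and using \eqref{eq:decay}, we get $\delta_j\leq Nar^{1-\ep}(1+t_{j-1}^{-1/2})$. Therefore the right-hand side of \eqref{eq:telescope} is at most
$$Nar^{-1-\ep}=Na^{1-(1+\ep)/\beta}\leq Na^{\lambda-3\ep}.$$
In the last step we used $1/\beta\leq(1-\lambda)(1+\alpha)$ and $\alpha\leq\ep$. This proves (iii).

\textbf{(Step 3)} By (iii), two solutions with the same noise and initial data are limits of the same family $u^a$. Being continuous, they are indistinguishable. A nonnegative solution exists on some probability space, by the usual tightness argument applied to $(u^a,F)$; see \cite[Theorem 1.2]{MPS} and \cite{HKY}. By (iii) again, that solution is an adapted functional of its noise. The same functional defines a solution for any noise with the same law. This proves (i). Finally, \eqref{eq:contraction} and the comparison principle pass to the limit $a\downarrow0$, which gives (ii).
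\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:boundary}]
For (i) we may assume $r\leq r_0$ and $4r^2\leq t$. Put $\tilde u=u_{r,t-2r^2,x}$ and $v=\tilde u(0,\cdot)$. The event in (i) is
$$\cE=\Big\{\sup_{B_1}\tilde u(2,\cdot)>0,\ \inf_{B_1}\tilde u(2,\cdot)<1\Big\}.$$
On $\{m(v)\leq r^{-\ep}\}$, Lemma \ref{lem:extinct} gives $\dP(\cE\mid v)\leq N\om(v)^\theta\leq Nr^{-2\ep}\Theta(v)$. By \eqref{eq:decay},
$$\dP(\cE,\ m(v)\leq r^{-\ep})\leq Nr^{1-3\ep}.$$

Next, $\dE\om(v)\leq Nr^{-\beta}$. So by Lemma \ref{lem:moments}(ii), $\|\tilde u(2,\cdot)\|_{C^{1/4}(B_1)}\leq r^{-\beta-1}$ outside an event of probability $Nr$. When this bound holds, $\cE$ forces $\tilde u(2,y)\leq2$ at some point $y$ of a fixed $r^{4(\beta+1)}$-net of $B_1$. The net can be chosen with at most $Nr^{-4d(\beta+1)}$ points. By \eqref{eq:lowtail} with $p$ large,
$$\dP(\cE,\ m(v)>r^{-\ep})\leq Nr+Nr^{p\ep-4d(\beta+1)}\leq Nr .$$
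This proves (i).

Cover $B_R$ by $N(R)r^{-d}$ balls of radius $r$. By (i), the expected number of these balls that meet $\Gamma_t$ is at most $N(R)r^{1-d-3\ep}$. By Fatou's lemma, the $s$-dimensional Hausdorff measure of $\Gamma_t\cap B_R$ vanishes almost surely for each $s>d-1+3\ep$. This is (ii).

For (iii), fix $r\leq r_0\wedge\sqrt t$. If $u_0$ has compact support, then $\dE\om(v_{r,t-r^2,x})\leq N(r)e^{-|x|}$. By Lemma \ref{lem:extinct} and the Borel--Cantelli lemma, $\{u(t,\cdot)>0\}$ is almost surely bounded, as in \cite{HKY}. Every line that meets a bounded open set also meets its boundary. So if $u(t,\cdot)\not\equiv0$, the projection of $\Gamma_t$ to a hyperplane has nonempty interior, and $\Gamma_t$ has positive $(d-1)$-dimensional measure. When $\alpha=0$, assertion (ii) holds for every small $\ep>0$, which gives the last statement.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

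The following lemma treats noise that is constant in space. It is proved in Section \ref{sec:const}.

\begin{lemma}\label{lem:const}
Let $\ep\in(0,1)$ and $\theta\in(0,1/2]$ with $\theta\beta_*\leq1$. There are $N$ and $r_1>0$, depending only on $d,I,\ep,\theta$, with the following property. Let $f\equiv2$, and let $u$ be an $f$-solution on $[0,1]$ from $v$, where $v(x)\leq\Xi e^{2|x|}$ for some $\Xi\geq1$. Then
$$\dE\,\Theta(v_{r,1-r^2,0})\leq N\,\Xi^4r^{1-\ep}\qquad\text{for all }r\leq r_1 .$$
\end{lemma}

We also need two heat kernel bounds. Let $s\in[1/2,1]$ and $k\geq1$. Since $p_s(x)\leq N(k)e^{-k|x|}$,
\begin{equation}\label{eq:K1}
\int p_s(z-\rho y)e^{-|y|}\,dy\leq N(k)e^{-k|z|}\qquad\text{if }0<\rho\leq1/(2k).
\end{equation}
For $|z|\leq1/\rho$ we have $p_s(z-\rho y)\leq Np_1(z)e^{|y|/2}$. Using \eqref{eq:K1} with $k=2$ for $|z|>1/\rho$, we get
$$\int p_s(z-\rho y)e^{-|y|}\,dy\leq N\big(p_1(z)+e^{-1/\rho}e^{-|z|}\big)\qquad\text{if }0<\rho\leq1/4 .$$
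By Lemma \ref{lem:moments}(i), it follows that for $s\in[1/2,1]$ and $\rho\leq1/4$,
\begin{align}
\dE\,\om(v_{\rho,s,0})&\leq N\rho^{-\beta}\big(m(v)+e^{-1/\rho}\om(v)\big),\label{eq:K2}\\
\|\om(v_{\rho,s,0})\|_4&\leq N\rho^{-\beta}\big(1+m(v)+e^{-1/\rho}\om(v)\big).\label{eq:K3}
\end{align}

\begin{proof}[\bf Proof of Lemma \ref{lem:key}]
It suffices to prove the inequality with $q^{1-4\ep}$ in place of $q^{1-\ep}$. Set
$$\ell:=\frac{2(\beta_*+1)}c,\qquad\theta:=\frac\ep\ell,\qquad\delta:=\frac{\ep}{4\beta_*+7},\qquad\rho:=q^\delta .$$
Then $\theta\leq c/2$ and $\theta\beta_*\leq\ep$. We take $q$ so small that $\rho\leq1/4$ and $q/\rho\leq r_1$. In this proof, $N$ does not depend on $q$ or $\eta$. We abbreviate
$$m=m(v),\qquad\om=\om(v),\qquad\Theta=\Theta(v),$$
and write $m'$, $\om'$, $\Theta'$ for the same functionals of $v_{q,1-q^2,0}$. By \eqref{eq:K2} and \eqref{eq:mbar}, $\dE\om'\leq Nq^{-\beta}\om$. There are four cases. The first three work for every $f\in\fF(1/4)$.

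\textbf{(Case 1)} $m\geq1/\rho$. Note that $q^\beta m'=P_{q^2}u(1-q^2,\cdot)(0)$. So Lemma \ref{lem:moments}(i) gives $\dP(q^\beta m'<m/2)\leq N(p)m^{-p}$ for every $p$. By H\"older's inequality,
\begin{align*}
\dE\Theta'&\leq(\dE\om')^\theta\big(\dE(1+m')^{-2/(1-\theta)}\big)^{1-\theta}\\
&\leq N(p)\,q^{-\beta\theta}\,\om^{\,\theta}\big(q^{2\beta}m^{-2}+m^{-p(1-\theta)}\big).
\end{align*}
We have $\beta(2-\theta)>1$. Choose $p$ with $p(1-\theta)=2+(1+\beta_*)/\delta$. Then $m^{-p(1-\theta)}\leq q^{1+\beta_*}m^{-2}$, and hence $\dE\Theta'\leq Nq\,\Theta$.

\textbf{(Case 2)} $m<1/\rho$ and $\om\geq e^{1/\rho}$. Here $\Theta\geq\rho^2\om^{\,\theta}/4$. By \eqref{eq:K2},
$$\dE\om'\leq Nq^{-\beta}(\rho^{-1}+e^{-1/q}\om)\leq Nq^{-\beta}\rho^{-1}e^{-1/\rho}\,\om .$$
The factor $e^{-\theta/\rho}=\exp(-\theta q^{-\delta})$ decays faster than any power of $q$. So $\dE\Theta'\leq(\dE\om')^\theta\leq Nq\,\Theta$.

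\textbf{(Case 3)} $\om\leq q^\ell$. Here $\Theta\geq\om^{\,\theta}/N$ by \eqref{eq:mbar}. By Lemma \ref{lem:extinct}, $u(1-q^2,\cdot)$ vanishes on $B_1$ outside an event of probability at most $Nq^{c\ell}$. When it vanishes there, $\om'$ equals
$$\om'':=q^{-\beta}\int_{|y|\geq1/q}u(1-q^2,qy)e^{-|y|}\,dy .$$
By \eqref{eq:mbar}, $\dE\om''\leq Nq^{-\beta}e^{-1/(2q)}\om$. Since $c\ell(1-\theta)\geq\beta_*+1$, H\"older's inequality gives
$$\dE\Theta'\leq N(\dE\om')^\theta q^{c\ell(1-\theta)}+(\dE\om'')^\theta\leq Nq\,\om^{\,\theta}\leq Nq\,\Theta .$$

\textbf{(Case 4)} $m<1/\rho$ and $q^\ell<\om<e^{1/\rho}$. Fix $q$. Consider any sequences $\eta_n\to0$, $\lambda_n\in I$ and $f_n\in\fF(\eta_n)$, and corresponding solutions $u_n$ whose initial values fall in this case. Let $\Theta_n'$ be the value of $\Theta'$ for $u_n$. We claim that
\begin{equation}\label{eq:compact}
\limsup_{n\to\infty}\dE\Theta_n'\leq N_0\,q^{1-\ep}\rho^{-4\beta_*-5},
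\end{equation}
where $N_0$ depends only on $d,I,\ep$.

By Lemma \ref{lem:moments}(ii), the fields $u_n$ are tight in $C([1/2,1]\times\dR^d)$ with the locally uniform topology. The variables $\sup_{[1/2,1]\times\dR^d}e^{-2|x|}u_n$ are bounded in every $L_p(\Omega)$. Passing to a subsequence that attains the $\limsup$, we may assume that $\lambda_n\to\lambda\in I$ and that $u_n\to u$ in law. The exponents $\beta_n$ converge to $1/(1-\lambda)$.

We have $f_n\to2$ pointwise off the origin, and $f_n\leq2(1+|x|^{-1/4})$. Hence the quadratic variations \eqref{eq:qv} converge. By the moment bounds, $u$ solves the martingale problem with $f\equiv2$ on $[1/2,1]$, and it satisfies Definition \ref{def:sol}(i) with $A=2$. The same bounds control the tails of the integrals defining $\om'$ and $m'$, because $q\leq1/4$. They also give uniform integrability. So $\dE\Theta_n'\to\dE\Theta'$, where $\Theta'$ now refers to $u$.

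Let $\Xi:=1+\sup_ye^{-2|y|}v_{\rho,1-\rho^2,0}(y)$, and let $\Xi_n$ be the same quantity for $u_n$. Apply Lemma \ref{lem:moments}(ii) to $(u_n)_{\rho,1-2\rho^2,0}$ at time $1$, and then apply \eqref{eq:K3}. Since $m<1/\rho$ and $\om<e^{1/\rho}$, this gives $\|\Xi_n\|_4\leq N\rho^{-\beta_*-1}$. By lower semicontinuity, $\Xi$ obeys the same bound. Now apply Lemma \ref{lem:const} to $u_{\rho,1-\rho^2,0}$ with $r=q/\rho$:
$$\dE\Theta'\leq N(q/\rho)^{1-\ep}\,\dE\Xi^4\leq N_0\,q^{1-\ep}\rho^{-4\beta_*-5}.$$
This proves \eqref{eq:compact}.

As the sequences were arbitrary, there is $\eta=\eta(q)>0$ such that $\dE\Theta'\leq2N_0q^{1-\ep}\rho^{-4\beta_*-5}$ in Case 4 whenever $f\in\fF(\eta)$. On the other hand, $\Theta\geq q^{\ell\theta}\rho^2/4=q^\ep\rho^2/4$. Hence
$$\dE\Theta'\leq8N_0\,q^{1-2\ep}\rho^{-4\beta_*-7}\,\Theta=8N_0\,q^{1-3\ep}\,\Theta .$$

In all four cases, $\dE\Theta'\leq Nq^{1-3\ep}\Theta$ for $f\in\fF(\eta(q))$. We finish by fixing $q$ with $Nq^\ep\leq1$.
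\end{proof}

\section{Proof of Lemma \ref{lem:const}}\label{sec:const}

In this section $f\equiv2$. Put $\kappa:=\lambda/(1-\lambda)$, so that $\beta=1+\kappa$. The covariation in \eqref{eq:qv} now has rank one. So, on an extension of the probability space, there is a standard Brownian motion $W$ such that
$$du=\Delta u\,dt+\sqrt2\,u^\lambda\,dW_t$$
in the weak sense. Indeed, take $dW=dM(p_1)/(\sqrt2(u^\lambda,p_1))$ when $u(t,\cdot)\not\equiv0$, and use an independent Brownian motion at the remaining times.

Let $J(w):=((1-\lambda)w_+)^\beta$, so that $J'=J^\lambda$. Formally, $u=J(w)$ where
$$dw=\Big[\Delta w+\frac\kappa w\,(|\nabla w|^2-1)\Big]dt+\sqrt2\,dW_t .$$
We regularize the singular coefficient as follows. Let $b_1\in C^\infty(\dR)$ be convex, equal to $\kappa/w$ on $[1,\infty)$, and affine on $(-\infty,0]$. For $\nu\in(0,1]$, put $b_\nu(w)=\nu^{-1}b_1(w/\nu)$. This function is positive and globally Lipschitz, and by convexity
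\begin{equation}\label{eq:bprime}
b_\nu'(w)\leq-\kappa\,(w\vee\nu)^{-2}\qquad\text{for all }w\in\dR .
\end{equation}
Let $\sigma_\nu$ be the solution of $\sigma_\nu'=b_\nu\sigma_\nu$ that equals $J'$ on $[\nu,\infty)$. It is positive and increasing, with Gaussian decay at $-\infty$. Put $J_\nu(w)=\int_{-\infty}^w\sigma_\nu$. We have $\sigma_\nu(w)=\nu^\kappa\sigma_1(w/\nu)$, and the functions $J_1-J$ and $\sigma_1-J^\lambda$ are bounded. Hence
\begin{equation}\label{eq:Jnu}
\sup|J_\nu-J|\leq N\nu^\beta,\qquad\sup|\sigma_\nu-J_\nu^\lambda|\leq N\nu^\kappa .
\end{equation}

Let $w_0$ be smooth and bounded, with bounded derivatives. For a continuous path $Y$ with $Y_0=0$, define $w=z+Y_t$, where
\begin{equation}\label{eq:z}
\partial_tz=\Delta z+b_\nu(z+Y_t)\,(|\nabla z|^2-1),\qquad z(0,\cdot)=w_0 .
\end{equation}
This semilinear equation has a unique classical solution, with bounded spatial derivatives of all orders, for as long as $z$ and $\nabla z$ remain bounded. The solution depends differentiably on $Y$. Comparison with spatially constant solutions bounds $z$ on bounded time intervals. Since $b_\nu>0$, it also gives
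\begin{equation}\label{eq:supw}
w(t,x)\leq\sup w_0+Y_t .
\end{equation}
Differentiating \eqref{eq:z}, we find that $G:=|\nabla w|^2$ satisfies
\begin{equation}\label{eq:G}
\partial_tG=\Delta G+2b_\nu(w)\nabla w\cdot\nabla G-2|D^2w|^2+2b_\nu'(w)\,G(G-1).
\end{equation}
Because $b_\nu'\leq0$, every constant $L^2\geq1$ is a supersolution of \eqref{eq:G}. Thus a bound $|\nabla w|\leq L$ with $L\geq1$ is preserved in time, and the solution is global.

From now on we take $Y=\sqrt2\,W$. By It\^o's formula and $\sigma_\nu'=b_\nu\sigma_\nu$, the field $U:=J_\nu(w)$ satisfies
\begin{equation}\label{eq:U}
dU=\Delta U\,dt+\sqrt2\,\sigma_\nu(w)\,dW_t .
\end{equation}
By \eqref{eq:supw}, all moments of $U$ and $\sigma_\nu(w)$ are bounded on $[0,1]\times\dR^d$.

The next lemma is the source of the exponent $1$. Its bound does not depend on $\nu$.

\begin{lemma}\label{lem:density}
If $|\nabla w_0|\leq L$ with $L\geq1$, then for all $t>0$ and $x\in\dR^d$ the random variable $w(t,x)$ has a density bounded by $L^2t^{-1/2}$.
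\end{lemma}

\begin{proof}
For $s\leq t$ write $Y_s=Y^0_s+\xi s$, where $\xi:=Y_t/t$. The variable $\xi$ is centered Gaussian with variance $2/t$, and it is independent of the bridge $Y^0$. Fix $Y^0$ and regard $w$ as a function of $\xi$. By \eqref{eq:z}, $\psi:=\partial_\xi w$ solves
$$(\partial_s-\cA)\psi=1,\qquad\psi(0,\cdot)=0,$$
where
$$\cA:=\Delta+2b_\nu(w)\nabla w\cdot\nabla+b_\nu'(w)(G-1).$$
The zero-order coefficient of $\cA$ has no sign, and it is not bounded uniformly in $\nu$. Nevertheless, \eqref{eq:G} provides a subsolution:
$$(\partial_s-\cA)(1+G)=-2|D^2w|^2+b_\nu'(w)(G-1)^2\leq0 .$$
Since $G\leq L^2$, the function $\underline\psi:=s(1+G)/(1+L^2)$ satisfies $(\partial_s-\cA)\underline\psi\leq1$. For fixed $\nu$ and $Y$, the coefficients of $\cA$ are bounded on $[0,t]\times\dR^d$. So the maximum principle gives
$$\partial_\xi w(t,x)\geq\underline\psi(t,x)\geq\frac t{1+L^2}.$$
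The density of $\xi$ is at most $(t/4\pi)^{1/2}$. Hence, given $Y^0$, the density of $w(t,x)$ is at most $(1+L^2)(4\pi t)^{-1/2}\leq L^2t^{-1/2}$.
\end{proof}

We next compare $U$ with the arbitrary solution $u$. We use the Yamada--Watanabe argument for the positive part of $U-u$ only. Then the error involves the small values of $U$, which Lemma \ref{lem:density} controls, and nothing needs to be known about those of $u$.

\begin{lemma}\label{lem:compare}
If $J(w_0)\leq v$, then
$$\lim_{\nu\downarrow0}\ \sup_{t\leq1}\sup_x\dE\big(U(t,x)-u(t,x)\big)_+=0 .$$
\end{lemma}

\begin{proof}
Let $L_0:=1\vee\sup|\nabla w_0|$ and $D:=U-u$. For $a\in(0,1)$, choose a convex $\Phi\in C^2(\dR)$ such that
$$\Phi=0\text{ on }(-\infty,a],\qquad\Phi'=1\text{ on }[2a,\infty),\qquad\Phi''\leq2/a .$$
Then $\Phi(D)\geq D_+-2a$. By \eqref{eq:Jnu}, $\Phi(D(0,\cdot))=0$ for small $\nu$.

For $\tau>0$ the process $P_\tau D(s,\cdot)(y)$ is a semimartingale. Apply It\^o's formula to $\Phi(P_\tau D)$, and use $\Phi'(X)\Delta X\leq\Delta\Phi(X)$. Then integrate against the backward heat kernel, take expectations, and let $\tau\downarrow0$. The limit is justified by the continuity of $u$ and by Lemma \ref{lem:moments}(i). We obtain
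\begin{equation}\label{eq:YW}
\dE\Phi(D(t,x))\leq\int_0^tP_{t-s}\,\dE\big[\Phi''(D)\,(\sigma_\nu(w)-u^\lambda)^2\big](s,\cdot)(x)\,ds .
\end{equation}
Suppose $\Phi''(D)\neq0$. Since $u\geq0$, we then have $U\geq a$ and
$$0\leq U^\lambda-u^\lambda\leq DU^{\lambda-1}\leq2aU^{\lambda-1}.$$
For small $\nu$, \eqref{eq:Jnu} shows that $U\geq a$ implies $J(w)/2\leq U\leq2J(w)$. In that case $U^{\lambda-1}\leq N/w$ and $w\geq a^{1-\lambda}/N$. By \eqref{eq:Jnu} and Lemma \ref{lem:density}, the expectation inside \eqref{eq:YW} is therefore at most
$$\frac{N\nu^{2\kappa}}a+Na\,\dE\big[w^{-2}\bi_{\{w\geq a^{1-\lambda}/N\}}\big]\leq\frac{N\nu^{2\kappa}}a+NL_0^2s^{-1/2}a^\lambda .$$
Hence $\limsup_{\nu\downarrow0}\sup_{t,x}\dE D_+\leq2a+NL_0^2a^\lambda$. Now let $a\downarrow0$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:const}]
Put
$$k:=\frac8\ep\Big(\beta_*+\frac1\theta\Big),\qquad r_1:=\frac1{2k+6},\qquad R:=\frac\ep8\log\frac1r .$$
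Since $v$ is continuous, we can choose $w_0$, smooth and bounded with bounded derivatives, such that
$$J(w_0)\leq v\ \text{ on }\dR^d,\qquad v-J(w_0)\leq e^{-kR}\ \text{ on }B_R,\qquad w_0\leq0\ \text{ outside }B_{R+1}.$$
Then $\sup w_0\leq N\Xi e^{2R}$. The Lipschitz constant of $w_0$ may be large, but it will not enter the estimate. Define
$$v':=v_{r,1-r^2,0},\qquad\tilde w(y):=r^{-1}w(1-r^2,ry),\qquad V:=J(\tilde w).$$

\textbf{(Step 1)} We replace $v'$ by $V$. By \eqref{eq:Jnu}, $V$ differs from $r^{-\beta}U(1-r^2,r\,\cdot)$ by at most $Nr^{-\beta}\nu^\beta$. So Lemma \ref{lem:compare} gives
\begin{equation}\label{eq:oneside}
\lim_{\nu\downarrow0}\dE\,\om\big((V-v')_+\big)=0 .
\end{equation}
The means of $u$ and $U$ solve the heat equation. Using \eqref{eq:oneside}, and then \eqref{eq:K1} with $k+3$ in place of $k$, we get
\begin{align*}
\limsup_{\nu\downarrow0}\dE\,\om\big((v'-V)_+\big)&\leq r^{-\beta}\int P_{1-r^2}\big(v-J(w_0)\big)(ry)\,e^{-|y|}\,dy\\
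&\leq Nr^{-\beta}\,\Xi\,e^{-kR}\leq N\Xi\,r^{1/\theta}.
\end{align*}
If $m((V-v')_+)\leq1$, then $1+m(V)\leq2(1+m(v'))$. Therefore
$$\Theta(v')\leq\om\big((v'-V)_+\big)^\theta+4\Theta(V)+\om(V)^\theta\,\bi_{\{m((V-v')_+)>1\}} .$$
The expectation of the last term tends to $0$ as $\nu\downarrow0$. This follows from H\"older's inequality and \eqref{eq:oneside}, since $\dE\om(V)$ stays bounded. Hence
\begin{equation}\label{eq:reduce}
\dE\Theta(v')\leq N\Xi\,r+4\limsup_{\nu\downarrow0}\dE\Theta(V).
\end{equation}

\textbf{(Step 2)} We bound the gradient of $w$. Let
$$\Lambda:=1+\sup(w_0)_++\sqrt2\max_{t\leq1/4}W_t .$$
By \eqref{eq:supw} and \eqref{eq:bprime}, $b_\nu'(w)\leq-\kappa\Lambda^{-2}$ on $[0,1/4]\times\dR^d$. So $1+\Lambda^2/(2\kappa t)$ is a supersolution of \eqref{eq:G} on $(0,1/4]$. Consequently,
$$|\nabla w(t,\cdot)|\leq L:=(1+2\Lambda^2/\kappa)^{1/2}\qquad\text{for all }t\geq1/4 .$$
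The variable $L$ is measurable with respect to $\cG:=\sigma(W_t:t\leq1/4)$, and
$$\dE L^4\leq N\Xi^4e^{8R}=N\Xi^4r^{-\ep}.$$

\textbf{(Step 3)} The function $\tilde w$ is $L$-Lipschitz. Write $\zeta:=\tilde w(0)$. Then
$$\om(V)\leq\int(\zeta+L|y|)_+^\beta\,e^{-|y|}\,dy .$$
If $|\zeta|\leq2L$, this is at most $NL^\beta$. If $\zeta<-2L$, it is at most $NL^\beta e^{-|\zeta|/(2L)}$. If $\zeta>2L$, it is at most $N\zeta^\beta$. In the last case we also have $\tilde w\geq\zeta/2$ on $B_1$, so $m(V)\geq\zeta^\beta/N$. Since $\beta\theta\leq1$ and $\beta(2-\theta)\geq3/2$, in all three cases
$$\Theta(V)\leq NL\,(1+|\zeta|/L)^{-3/2}.$$
Apply Lemma \ref{lem:density} from time $1/4$ on. It shows that, given $\cG$, the variable $\zeta$ has a density bounded by $2rL^2$. Hence $\dE[\Theta(V)\mid\cG]\leq NrL^4$. By Step 2, $\dE\Theta(V)\leq N\Xi^4r^{1-\ep}$, uniformly in $\nu$. In view of \eqref{eq:reduce}, the lemma is proved.
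\end{proof}

\section{Proof of Lemma \ref{lem:extinct}}\label{sec:extinct}

We may assume that $\ep_0:=\om(v)^{1/2}$ is positive and smaller than a constant depending on $d$ and $I$. Put
$$c_0:=\frac1{4d+5},\qquad c_1:=\frac{c_0(1-\max I)}6,\qquad\ep_{k+1}:=\ep_k^{1+c_1}.$$
For $k\geq0$ define
$$Q_k:=\big[\tfrac12-2^{-k-2},4\big]\times B_{1+2^{-k}},\qquad S_k:=\int_{Q_k}u\,dx\,dt,\qquad T_k:=\int_{Q_{k+1}}u^\lambda\,dx\,dt,$$
and let $H:=\|u\|_{C^{1/4}(Q_0)}$. By Lemma \ref{lem:moments} and \eqref{eq:mbar},
\begin{equation}\label{eq:start}
\dP(S_0>\ep_0)+\dP\big(H>\ep_0^{-c_0/2}\big)\leq N\ep_0^{c_0/2}.
\end{equation}

\textbf{(Step 1)} We show that $T_k$ is unlikely to be much larger than $S_k$. Choose a smooth $\phi_k(t,x)\in[0,1]$ that equals $1$ on $Q_{k+1}$, vanishes on $([0,4]\times\dR^d)\setminus Q_k$, and satisfies $|\partial_t\phi_k|+|\Delta\phi_k|\leq N4^k$. The local martingale
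$$X_t:=(u(t,\cdot),\phi_k(t,\cdot))-\int_0^t\big(u(s,\cdot),(\partial_s+\Delta)\phi_k(s,\cdot)\big)\,ds$$
starts from $0$. Since $u\geq0$, we have $X_t\geq-N4^kS_k$ for all $t\leq4$.

Every $f\in\fF(1/4)$ satisfies $f\geq1$ on $B_4$. So \eqref{eq:qv} and the Cauchy--Schwarz inequality give $\langle X\rangle_4\geq T_k^2/4$. Now $X$ is a time-changed Brownian motion, and a Brownian motion stays above $-x$ up to time $y^2$ with probability at most $x/y$. Hence
\begin{equation}\label{eq:step}
\dP\big(S_k\leq\ep_k,\ T_k>\ep_k^{1-c_1}\big)\leq N4^k\ep_k^{c_1}.
\end{equation}

\textbf{(Step 2)} Let $K:=\sup_{Q_k}u$, and suppose $K>0$. On the part of $Q_k$ within distance $(K/2H)^4$ of a maximum point, we have $u\geq K/2$. Thus $S_k\geq K(K/H)^{4(d+1)}/N$, that is,
$$K\leq NS_k^{c_0}H^{1-c_0}.$$
Suppose that $H\leq\ep_0^{-c_0/2}$, $S_k\leq\ep_k$ and $T_k\leq\ep_k^{1-c_1}$. Then $K\leq N\ep_k^{c_0/2}$. Since $\ep_0$ is small, it follows that
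$$S_{k+1}\leq K^{1-\lambda}T_k\leq N\ep_k^{1+2c_1}\leq\ep_{k+1}.$$
So, outside the events in \eqref{eq:start} and \eqref{eq:step}, we have $S_k\leq\ep_k$ for all $k$. This forces $u=0$ on $[1/2,4]\times B_1$. The excluded events have total probability at most
$$N\ep_0^{c_0/2}+N\sum_{k\geq0}4^k\ep_k^{c_1}\leq N\ep_0^{c_1}.$$
The lemma follows with $c=c_1/2$.\qed

\appendix

\section{Proof of Lemma \ref{lem:moments}}\label{sec:moments}

The argument is classical; compare \cite{CH,MPS}. We include it because we need constants that are uniform in $v$ and $f$.

The local martingales $M(\phi)$ extend to a martingale measure. By Definition \ref{def:sol}(i), the weak formulation extends to the heat kernel as in \cite[Theorem 2.1]{Shiga}. Thus, for $s\leq t$,
\begin{equation}\label{eq:mild}
P_{t-s}u(s,\cdot)(x)=P_tv(x)+\int_0^s\!\!\int p_{t-s'}(x-y)\,M(ds',dy).
\end{equation}
For $0<s<t\leq4$ and $\tau=s(t-s)/t$, we have the Brownian bridge identity
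$$p_{t-s}(x-y)\,p_s(y-z)=p_t(x-z)\,p_\tau\big(y-z-\tfrac st(x-z)\big).$$
Also $\sup(p_\tau*f)\leq N\tau^{-1/8}$. So for every $\varphi\geq0$,
\begin{equation}\label{eq:bridge}
\begin{aligned}
\iint p_{t-s}(x-y)p_{t-s}(x-y')f(y-y')&\,P_s\varphi(y)\,P_s\varphi(y')\,dy\,dy'\\
&\leq N\big(s^{-1/8}+(t-s)^{-1/8}\big)\big(P_t\varphi(x)\big)^2 .
\end{aligned}
\end{equation}

Let $A\geq0$ be as in Definition \ref{def:sol}. Let $\tau_n$ be the first time at which $\sup_xe^{-(A+1)|x|}u(t,x)\geq n$. For $\delta>0$, put $\varphi(x)=1+v(x)+\delta e^{(A+1)|x|}$ and
$$K(t):=\sup_x\frac{\|u(t,x)\bi_{\{t<\tau_n\}}\|_p}{P_t\varphi(x)}\leq\frac n\delta .$$
We apply the Burkholder--Davis--Gundy and Minkowski inequalities to \eqref{eq:mild}, and use $u^\lambda\leq1+u$ and \eqref{eq:bridge}. This gives
$$K(t)^2\leq N+N\int_0^t\big(s^{-1/8}+(t-s)^{-1/8}\big)K(s)^2\,ds .$$
By the Cauchy--Schwarz inequality, $K(t)^4\leq N+N\int_0^tK(s)^4ds$. So $K\leq N$ by Gronwall's lemma. Letting $n\to\infty$ and $\delta\downarrow0$, we obtain
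\begin{equation}\label{eq:linear}
\|u(t,x)\|_p\leq N(1+P_tv(x)).
\end{equation}
In particular, the stochastic integral in \eqref{eq:mild} has mean zero.

Fix $(t,x)$ and put $\gamma:=1+P_tv(x)$. Since $z^\lambda\leq\gamma^{\lambda-1}z+\gamma^\lambda$ for $z\geq0$, \eqref{eq:linear} implies
$$\|u(s,y)^\lambda\|_p\leq NP_s\varphi(y),\qquad\text{where now }\varphi:=\gamma^{\lambda-1}(1+v)+\gamma^\lambda .$$
Here $P_t\varphi(x)=2\gamma^\lambda$. A second application of \eqref{eq:bridge} bounds the $L_p(\Omega)$ norm of the integral in \eqref{eq:mild} by $N\gamma^\lambda$. This proves (i).

For (ii), \eqref{eq:linear} and \eqref{eq:mbar} give $\|u(s,y)\|_p\leq N(1+\om(v))e^{|y|}$ for $s\in[\tau/2,4]$. Write the mild equation starting from time $\tau/2$, and use $f\leq2(1+|x|^{-1/4})$. The standard estimates for increments of the heat kernel (see \cite{SS,MPS}) yield
$$\|u(t,y)-u(t',y')\|_p\leq N(1+\om(v))e^{|x|}\big(|t-t'|+|y-y'|\big)^{3/8}$$
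for $t,t'\in[\tau,4]$ and $y,y'\in B_2(x)$. Kolmogorov's criterion, with $p$ large, gives the bound on the $C^{1/4}$ norm. The last assertion follows by summing over $x\in d^{-1/2}\dZ^d$.\qed

\end{document}
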